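\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbf P}
\newcommand{\OO}{\mathcal O}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Multiplication maps on smooth toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a numerical criterion for the surjectivity of
$H^0(L_1)\otimes H^0(L_2)\to H^0(L_1\otimes L_2)$, where $L_1$ and $L_2$ are
nef line bundles on a smooth projective toric variety. It is enough that, on
each extremal invariant curve, both degrees be at least the total negativity
of the normal bundle minus one. This bound is sharp, and it involves neither
the dimension nor the characteristic. It answers Oda's question positively
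when all elementary contractions are projective bundles or smooth blow-downs.
\end{abstract}

\maketitle

\section*{\bf Introduction}

The purpose of this article is to deduce the surjectivity of multiplication
maps on toric varieties from intersection numbers with invariant curves.
Musta\c{t}\u{a} \cite{Mu} used these numbers to control global generation and
very ampleness, and obtained in this way a strong toric form of Fujita's
conjecture. The next property in this sequence is normal generation.

Let $X$ be a smooth projective toric variety of dimension $n$, with prime
invariant divisors $D_1,\ldots,D_d$. Oda \cite{Od} asked whether the map
$$\mu(L_1,L_2)\colon H^0(L_1)\otimes H^0(L_2)\longrightarrow
H^0(L_1\otimes L_2)$$
is surjective whenever $L_1$ is ample and $L_2$ is nef. In particular, he
asked whether every ample line bundle on $X$ is normally generated.

An invariant curve $C\subset X$, always assumed integral, is a projective
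line with normal bundle $\bigoplus_i\OO(c_i)$. We put
$$\nu^+(C)=\sum_i\max(c_i,0),\qquad \nu^-(C)=\sum_i\max(-c_i,0).$$

\begin{theorem}\label{negative}
Let $L_1$ and $L_2$ be nef line bundles on $X$ such that
$$(L_i\cdot C)\geq\nu^-(C)-1\qquad(i=1,2)$$
for every invariant curve $C$, or just for one invariant curve on each
extremal ray of the cone of curves. Then $\mu(L_1,L_2)$ is surjective.
\end{theorem}

The statement becomes false if $\nu^-(C)-1$ is replaced by $\nu^-(C)-2$.

We deduce it from a more flexible result. As in the vanishing theorem
\cite[Theorem 0.1]{Mu}, positivity is required only after a fractional
boundary has been added. We call a line bundle $L$ \emph{admissible} if it is
nef and there is a $\QQ$-divisor $E=\sum_ja_jD_j$ such that
\begin{equation}\label{adm}
((L+E)\cdot C)\geq 1+\nu^+(C)\quad\text{for every invariant curve }C,
\end{equation}
and such that either $0\leq a_j<1$ for all $j$, or $a_j=1$ for all $j$.

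\begin{theorem}\label{main}
If $L_1$ and $L_2$ are admissible, possibly for different divisors $E$, then
$\mu(L_1,L_2)$ is surjective. In particular, the section ring of an
admissible line bundle is generated in degree one.
\end{theorem}

These conditions can be read on the elementary contractions of $X$. The
nontrivial fibers of the contraction of an extremal ray $R$ are projective
spaces. We denote their dimension by $m(R)$, and the degree of their normal
bundle in $X$ by $-b(R)$. The contraction is a projective bundle when
$b(R)=0$, and a smooth blow-down when $b(R)=1$. Let $m(X)$ and $b(X)$ be the
largest values of $m(R)$ and $b(R)$.

\begin{corollary}\label{mori}
Let $X$ be as above, with $n\geq 1$.
\begin{enumerate}
\item If $b(X)\leq 1$, then $\mu(L_1,L_2)$ is surjective for all nef $L_1$
and $L_2$.
\item If $b(X)\leq 2$, then $\mu(L_1,L_2)$ is surjective for all ample $L_1$
and $L_2$.
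\item If $L$ is ample, then $L^s$ is normally generated for every positive
integer $s\geq\min\{b(X)-1,\,m(X)\}$.
\end{enumerate}
\end{corollary}

These results fall short of a complete answer to Oda's question. There are
ample line bundles which are not admissible, and we give an example in the
last section.

\medskip

We recall the closest earlier work. Oda's question has a positive answer on
surfaces, by Fakhruddin \cite{Fa}; see also \cite{HNPS}. Normal generation of
ample line bundles has recently been proved on smooth toric threefolds (see
Curtis and Liu \cite{CL} and the references there). It is also known when the
polytope is combinatorially a product of simplices (see Curtis, Le and Lowen
\cite{CLL}). Corey and Payne \cite{CP} have verified it for the anticanonical
bundles of smooth toric Fano varieties of dimension at most nine.

The general bounds grow with the dimension. For $L$ ample, $L^s$ is normally
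generated when $s\geq n-1$ (see \cite{EW} and \cite{BGT}). Gubeladze
\cite{Gu} proved that $L$ itself is normally generated if
$(L\cdot C)\geq 4n(n+1)$ for all invariant curves, and Haase and Hofmann
\cite{HH} halved this bound. These results apply to singular toric varieties
as well. For $L$ ample and $E=0$, condition (\ref{adm}) describes the deeply
smooth polytopes, which Crespo, Pelayo and Santos \cite{CPS} introduced in
their work on Ewald's conjecture.

Our argument is the following. Condition (\ref{adm}) provides a unit cube at
each vertex of the polytope of $L+E$. Averaging these cubes gives a zonotope
which fits in the polytopes of both $L_1+E_1$ and $L_2+E_2$. We show that
every translate of such an average contains a lattice point. For this we put
the edges of the cubes in radial isotropic position, a normalization due to
Barthe \cite{Ba} and Forster \cite{Fo}, and take a nearest lattice point.
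Related bounds for covering radii of lattice zonotopes appear in work of Henze
and Malikiosis \cite{HM} and of Alon, Buci\'c and Davies \cite{ABD}. Finally,
integrality allows us to remove $E$.

The first section translates (\ref{adm}) into a statement about polytopes.
The second contains the covering result. The theorems are proved in the third
section, and the fourth gives two examples.

\section{Divisors and cubes}

We work over an algebraically closed field of any characteristic, and we
refer to \cite{Fu} for toric varieties. Let $N$ and $M$ be the dual lattices,
and let $\Delta$ be the fan of $X$. The primitive generator of the ray of
$D_j$ is denoted by $v_j$. We identify a cone $S\in\Delta$ with the set of
indices of its rays, and we write $D_S=\sum_{j\in S}D_j$. We also put
$K=-\sum_jD_j$. For a maximal cone $\sigma$, let
$(e_{\sigma,j})_{j\in\sigma}$ be the basis of $M$ dual to
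$(v_j)_{j\in\sigma}$.

Let $C=V(\tau)$ be an invariant curve. Its normal bundle is
$\bigoplus_{j\in\tau}\OO(D_j\cdot C)$. Exactly two divisors $D_j$ with
$j\notin\tau$ meet $C$, and each has degree one on it. Moreover,
\begin{equation}\label{wall}
\sum_j(D_j\cdot C)\,v_j=0,\qquad (-K\cdot C)=2+\nu^+(C)-\nu^-(C).
\end{equation}

An invariant $\QQ$-divisor $F=\sum_jf_jD_j$ has the polytope
$$P_F=\{u\in M_\RR\mid\langle u,v_j\rangle\geq-f_j\text{ for all }j\}.$$
For each maximal cone $\sigma$ we put
$u_\sigma(F)=-\sum_{j\in\sigma}f_je_{\sigma,j}$. If $F$ is integral, the
characters $\chi^u$ with $u\in P_F\cap M$ form a basis of $H^0(\OO(F))$.

By \cite[Theorem 3.1]{Mu}, $F$ is nef if and only if it has nonnegative
degree on all invariant curves, and in this case its positive integral
multiples are globally generated. Hence (see \cite[Section 3.4]{Fu})
\begin{equation}\label{hull}
P_F=\operatorname{conv}\{u_\sigma(F)\mid\sigma\text{ maximal}\}
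\quad\text{if $F$ is nef.}
\end{equation}

\begin{lemma}\label{equiv}
For an invariant $\QQ$-divisor $F$, the following are equivalent.
\begin{enumerate}
\item[(i)] $(F\cdot C)\geq1+\nu^+(C)$ for every invariant curve $C$.
\item[(ii)] This inequality holds for one invariant curve on each extremal
ray.
\item[(iii)] $F-D_S$ is nef for every $S\in\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We claim that for every invariant curve $C=V(\tau)$,
$$\max_{S\in\Delta}\,(D_S\cdot C)=1+\nu^+(C).$$
This implies the lemma, since nefness can be tested on the extremal rays.

Let $I^+$ and $I^-$ be the sets of indices $j$ for which $(D_j\cdot C)$ is
positive, respectively negative. The set $I^-$ is contained in $\tau$, so it
is a cone. If $I^+$ were also a cone, the first relation in (\ref{wall})
would give a common point in the relative interiors of two distinct cones.
Therefore every $S\in\Delta$ omits an element of $I^+$. The positive
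intersection numbers are integers with sum $2+\nu^+(C)$, so
$(D_S\cdot C)\leq1+\nu^+(C)$. Equality holds for $S=\sigma\cap I^+$, where
$\sigma$ is a maximal cone containing $\tau$.
\end{proof}

For a maximal cone $\sigma$ we consider the cube
$$Q_\sigma(F)=u_\sigma(F)+\sum_{j\in\sigma}[0,1]\,e_{\sigma,j}.$$
Its center is $u_\sigma(F+\tfrac12K)$.

\begin{lemma}\label{cubes}
If $F$ satisfies the conditions of Lemma~\ref{equiv}, then
$Q_\sigma(F)\subset P_F$ for every maximal cone $\sigma$, and $F+\frac12K$ is
nef.
\end{lemma}

\begin{proof}
The vertices of $Q_\sigma(F)$ are the points $u_\sigma(F-D_S)$ with
$S\subset\sigma$. Since $F-D_S$ is nef, such a point lies in
$P_{F-D_S}\subset P_F$. For the second assertion, (\ref{wall}) gives
$$((F+\tfrac12K)\cdot C)\geq\tfrac12(\nu^+(C)+\nu^-(C))\geq0$$
for every invariant curve $C$.
\end{proof}

The next lemma will allow induction on the dimension.

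\begin{lemma}\label{restrict}
Let $L$ be admissible. Then $L\otimes L'$ is admissible for every nef $L'$,
and $L|_Y$ is admissible for every prime invariant divisor $Y$.
\end{lemma}

\begin{proof}
The first assertion follows from the definition, using the same $E$. For the
second, let $Y=D_l$ and $E_Y=\sum_{j\neq l}a_jD_j|_Y$. The nonempty
intersections $D_j\cap Y$ with $j\neq l$ are the distinct prime invariant
divisors of $Y$. Hence the coefficients of $E_Y$ are of the required form.
If $C\subset Y$ is an invariant curve, then $0\leq a_l\leq1$ gives
\begin{align*}
((L|_Y+E_Y)\cdot C)&=((L+E)\cdot C)-a_l(Y\cdot C)\\
&\geq1+\nu^+(C)-\max((Y\cdot C),0).
\end{align*}
The last expression is $1+\nu^+(C)$ computed in $Y$.
\end{proof}

\section{Averages of lattice cubes}

In this section $M$ is any lattice of rank $n\geq1$. For a basis $B$ of $M$
we put $Z_B=\sum_{e\in B}[-\frac12,\frac12]\,e$.

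\begin{proposition}\label{cover}
Let $B_1,\ldots,B_r$ be bases of $M$, and let $\lambda_1,\ldots,\lambda_r$ be
nonnegative real numbers with sum one. Then every translate of the Minkowski
sum $Z=\sum_s\lambda_sZ_{B_s}$ contains a point of $M$.
\end{proposition}

\begin{proof}
Fix a basis $B=(b_1,\ldots,b_n)$ of $M$. For $i\neq j$, let $B_{ij}$ be the
basis obtained from $B$ by replacing $b_i$ with $b_i+b_j$. We may assume that
$B$ and all the $B_{ij}$ occur among the $B_s$ with positive weight. Indeed,
we can add them to the list with weights tending to zero, and rescale the
other weights. The resulting zonotopes converge to $Z$. If their translates by
a given vector all contain lattice points, then one lattice point occurs
infinitely often, and it lies in the translate of $Z$.

\smallskip

We first choose a scalar product. For a positive definite symmetric form $q$
on $M_\RR$, we write $q(e)=q(e,e)$, and we denote by $\det q$ the determinant
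in a basis of $M$. For a basis $B'$ of $M$, put
$$\varphi_{B'}(q)=\sum_{e\in B'}\log q(e)-\log\det q.$$
This is nonnegative by Hadamard's inequality, and it does not change when $q$
is rescaled.

We claim that $\Phi=\sum_s\lambda_s\varphi_{B_s}$ attains its minimum.
Consider the forms with $\det q=1$ and $\Phi(q)\leq t$, for a fixed $t$. On
this set $\varphi_B$ and all the $\varphi_{B_{ij}}$ are bounded. Since
$$\varphi_{B_{ij}}(q)-\varphi_B(q)=\log\frac{q(b_i+b_j)}{q(b_i)},$$
the triangle inequality shows that all the ratios $q(b_j)/q(b_i)$ are
bounded. The product $\prod_iq(b_i)=\exp\varphi_B(q)$ is bounded too. Hence
each $q(b_i)$ is bounded, and so are all the entries of $q$. A limit of
positive definite forms of determinant one is positive definite. Our set is
therefore compact, which proves the claim.

Let $q$ be a minimum point. Differentiating $\Phi$ in the direction of a
symmetric form $h$ gives
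$$\sum_s\lambda_s\sum_{e\in B_s}\frac{h(e,e)}{q(e)}
=\operatorname{tr}(q^{-1}h).$$
Given $z,w\in M_\RR$, take $h$ with $h(x,x)=q(x,z)\,q(x,w)$. The trace is
then $q(z,w)$. Since $w$ is arbitrary, we obtain
\begin{equation}\label{iso}
z=\sum_s\lambda_s\sum_{e\in B_s}\frac{q(z,e)}{q(e)}\,e
\quad\text{for every }z\in M_\RR.
\end{equation}

\smallskip

Now let $c\in M_\RR$. Choose $u\in M$ for which $q(u-c)$ is minimal, and put
$z=u-c$. For every $e\in M$ we have $q(z\pm e)\geq q(z)$, that is,
$|q(z,e)|\leq\frac12q(e)$. By (\ref{iso}) we get $z\in Z$, so that
$u\in c+Z$.
\end{proof}

\section{Surjectivity of multiplication maps}

\begin{proof}[Proof of Theorem~\ref{main}]
We use induction on $n$, the case $n=0$ being clear. For $i=1,2$, write
$L_i\simeq\OO(A_i)$ with $A_i=\sum_jd_{ij}D_j$. Let $E_i=\sum_ja_{ij}D_j$
satisfy (\ref{adm}) for $L_i$. Given $u\in P_{A_1+A_2}\cap M$, we have to
write $u=u_1+u_2$ with $u_i\in P_{A_i}\cap M$. Consider the nonnegative
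integers
$$x_j=\langle u,v_j\rangle+d_{1j}+d_{2j}.$$

Suppose first that $x_l=0$ for some $l$, and let $Y=D_l$. After adding
principal divisors to the $A_i$ and translating $u$ accordingly, we may assume
that $d_{1l}=d_{2l}=0$. Then $u$ lies in $M\cap v_l^\perp$, and it is a
lattice point of the polytope of $(A_1+A_2)|_Y$. By Lemma~\ref{restrict} and
induction, $u$ is a sum of lattice points of the polytopes of $A_1|_Y$ and
$A_2|_Y$. By (\ref{hull}), the polytope of $A_i|_Y$ is the convex hull of the
points $u_\sigma(A_i)$ with $l\in\sigma$. It is thus contained in $P_{A_i}$,
and this case is complete.

\smallskip

From now on we assume that $x_j\geq1$ for all $j$. Put
$$F_i=A_i+E_i,\qquad G_i=F_i+\tfrac12K,\qquad G=G_1+G_2.$$
The divisor $G$ is nef by Lemma~\ref{cubes}. The inequalities which express
that $u\in P_G$ are
\begin{equation}\label{slack}
x_j+a_{1j}+a_{2j}-1\geq0\qquad(1\leq j\leq d),
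\end{equation}
and they hold by our assumption. By (\ref{hull}) we can write
$$u=\sum_\sigma\lambda_\sigma u_\sigma(G),\qquad
\lambda_\sigma\geq0,\quad\sum_\sigma\lambda_\sigma=1,$$
where $\sigma$ runs over the maximal cones. If $E_1=-K$ or $E_2=-K$, then all
the inequalities (\ref{slack}) are strict. In that case $u$ is an interior
point of $P_G$, and we choose all the $\lambda_\sigma$ positive.

Define
$$c_i=\sum_\sigma\lambda_\sigma u_\sigma(G_i),\qquad
Z=\sum_\sigma\lambda_\sigma\sum_{j\in\sigma}
[-\tfrac12,\tfrac12]\,e_{\sigma,j}.$$
We have $c_1+c_2=u$, and Lemma~\ref{cubes} gives
\begin{equation}\label{inside}
c_i+Z=\sum_\sigma\lambda_\sigma Q_\sigma(F_i)\subset P_{F_i}.
\end{equation}
By Proposition~\ref{cover} there is a lattice point $u_1\in c_1+Z$. Since
$Z=-Z$, the lattice point $u_2=u-u_1$ lies in $c_2+Z$.

It remains to show that $u_i\in P_{A_i}$. As $u_i$ is a lattice point, it is
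enough to prove that
\begin{equation}\label{strict}
\langle u_i,v_j\rangle>-d_{ij}-1\quad\text{for all }j.
\end{equation}
If all the coefficients of $E_i$ are smaller than one, this follows from
(\ref{inside}).

Suppose that $E_i=-K$, and fix $j$. On every cube $Q_\sigma(F_i)$ the
function $\langle\,\cdot\,,v_j\rangle$ is at least $-d_{ij}-1$. Choose a
maximal cone $\sigma_0$ containing $-v_j$. Then
$\langle e_{\sigma_0,l},v_j\rangle\leq0$ for all $l\in\sigma_0$, and
$$Q_{\sigma_0}(F_i)=u_{\sigma_0}(A_i)-\sum_{l\in\sigma_0}[0,1]\,
e_{\sigma_0,l}.$$
On this cube our function is therefore at least
$\langle u_{\sigma_0}(A_i),v_j\rangle$. This number is at least $-d_{ij}$,
because $A_i$ is nef. Since $\lambda_{\sigma_0}>0$, the equality in
(\ref{inside}) gives (\ref{strict}). Hence $\mu(L_1,L_2)$ is surjective.

\smallskip

Finally, if $L$ is admissible, then so is $L^s$ for every $s\geq1$, by
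Lemma~\ref{restrict}. All the maps $\mu(L,L^s)$ are thus surjective, which
proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{negative}]
By (\ref{wall}), the inequality $(L_i\cdot C)\geq\nu^-(C)-1$ is equivalent to
$$((L_i-K)\cdot C)\geq1+\nu^+(C).$$
Lemma~\ref{equiv} shows that $L_i$ is admissible with $E=-K$, and
Theorem~\ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mori}]
We use Reid's description of toric extremal contractions \cite{Re}, in the
smooth case. Each extremal ray $R$ contains an invariant line $C$ lying in a
fiber $\PP^{m(R)}$. After renumbering, the relation (\ref{wall}) for $C$ has
the form
$$v_1+\cdots+v_{m(R)+1}=\sum_{j>m(R)+1}b_jv_j,\qquad b_j\geq0.$$
Thus $\nu^+(C)=m(R)-1$ and $\nu^-(C)=\sum_jb_j=b(R)$.

Assertions (1) and (2) now follow from Theorem~\ref{negative}, and so does
(3) when $s\geq b(X)-1$. If $s\geq m(X)$, then $L^s$ is admissible with $E=0$
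by Lemma~\ref{equiv}, and we apply Theorem~\ref{main}.
\end{proof}

{\bf Remark.} The choice $E=-\theta K$, with $\theta\in[0,1]$ rational,
interpolates between the two bounds. A nef line bundle $L$ is admissible if
there is one such $\theta$ for which
$$(L\cdot C)\geq(1-\theta)\,m(R)+\theta\,(b(R)-1)$$
for every extremal ray $R$, where $C$ is a line in a fiber of its
contraction.

\section{Two examples}

We first show that Theorem~\ref{negative} is sharp. Let $X$ be the smooth
surface whose rays are generated by $(\pm1,0)$, $(0,\pm1)$ and $(\pm1,\pm1)$.
Its invariant curves have self-intersection $-1$ or $-2$. Every nef line
bundle therefore satisfies $(L\cdot C)\geq\nu^-(C)-2$. The segments joining
the origin to $(1,1)$ and to $(1,-1)$ are the polytopes of nef line bundles
$L_1$ and $L_2$ on $X$. The point $(1,0)$ lies in their sum, but it is not a
sum of lattice points of the two segments. Hence $\mu(L_1,L_2)$ is not
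surjective. Since $b(X)=2$, the example also shows that the hypothesis of
Corollary~\ref{mori} (1) cannot be weakened to $b(X)\leq2$.

\smallskip

The second example shows a limit of our method. Let $X$ be the $\PP^3$-bundle
over $\PP^1$ with rays $v,v',w_0,\ldots,w_3$ and relations
$$w_0+w_1+w_2+w_3=0,\qquad v+v'=3(w_1+w_2+w_3).$$
Let $L$ be the ample line bundle of degree one on the two corresponding
extremal curves. Suppose that $E$ has coefficients in $[0,1]$ and satisfies
(\ref{adm}). Let $t$ be the sum of its coefficients at $w_1,w_2,w_3$. The
first curve gives $2+t\geq3$, while the second gives $3-3t\geq1$. These
inequalities are incompatible, so $L$ is not admissible. Nevertheless $L$ is
normally generated, because its polytope is combinatorially a product of two
simplices \cite{CLL}.

\end{document}
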